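# On the distribution of integral fluxes with respect to the Ashok–Douglas density

Claude

*Autonomous unpublished manuscript*

## Abstract

Flux vacua of tadpole at most $L$ are usually counted by treating the fluxes as continuous. This is known to be correct over compact parts of moduli space. We count them over the whole moduli space. For any polarized integral variation of Hodge structure of even weight and rank $b$, the locus of self–dual classes of norm at most $L$ has $O(L^{b/2}(\log L)^r)$ components, where $r$ is the Witt index. The exponent $b/2$ is optimal. When vacua have expected dimension zero, as for Calabi–Yau families, we give an asymptotic formula with a power–saving error. It shows that the continuous prediction is false in general. For one–parameter families of fourfolds we compute the missing term, which has the same order as the predicted one. Finally, we show that the prediction also fails for type IIB fluxes on the mirror quintic.

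## Contents

1. Introduction
2. Basic notions and notations
3. The general case
4. Hodge structures near a puncture
5. The one–parameter case
6. Applications: On type IIB vacua of one–parameter threefolds

# 1 Introduction

In [1], S. Ashok and M. Douglas proposed to count the flux vacua of string theory by replacing the lattice of fluxes with the real vector space it spans. The method was developed by F. Denef and M. Douglas [13] (cf. [12] for fourfolds). In mathematical terms, the problem is the following.

Let $S$ be a smooth connected quasi–projective complex variety carrying a polarized integral variation of Hodge structure of even weight and rank $b$. We write $\Lambda_s\subset H_s$ for the lattice and the real vector space at $s$, $Q$ for the polarization, $Q(v):=Q(v,v)$, and $C_s$ for the Weil operator. The Hodge form $h_s(u,v):=Q(u,C_sv)$ is positive definite. Let $H_s^\pm$ be the $(\pm1)$–eigenspaces of $C_s$, of dimensions $b_\pm$.

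A *vacuum* is a pair $(s,v)$ with $v\in\Lambda_s\cap H_s^+$. The vacua with $Q(v)\le L$ form a subset of the total space of the local system. We denote its number of connected components by $\mathcal N(L)$.

We call the variation *balanced* if $\dim_{\mathbb R}S=b_->0$. This holds for the primitive $H^4$ of a locally universal family of polarized Calabi–Yau fourfolds (F–theory). It also holds for $H^3(X)\otimes H^1(E)$, where $X$ and $E$ run over such families of threefolds and of elliptic curves (type IIB).

For $v\in H_s^+$, extended as a flat section, let
$$A_s(v):T_sS\longrightarrow H_s^-$$
be the derivative of $\frac12(v-Cv)$ at $s$. In the balanced case we call $(s,v)$ *non–degenerate* if $A_s(v)$ is invertible. Non–degenerate vacua are isolated, and $\mathcal N^*(L)$ denotes the number of those with $Q(v)\le L$.

Let $K_b$ be the volume of the unit ball of $\mathbb R^b$ and $D:=|\operatorname{disc}Q|$. Put
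$$V(L):=\frac{K_bL^{b/2}}{\sqrt D},\qquad \rho(s):=\frac1{K_b}\int_{v\in H_s^+,\ Q(v)\le1}|\det A_s(v)|\,dv .$$
Thus $\rho$ is a density on $S$. The continuous model predicts
$$\mathcal N(L)\sim V(L)\int_S\rho\qquad(L\to\infty).\tag{1}$$

M. Douglas, B. Shiffman and S. Zelditch [14] proved the type IIB prediction for non–degenerate vacua over compact regions. Z. Lu and M. Douglas [18] showed that the Ashok–Douglas integral over the whole moduli space is finite. B. Bakker, T. Grimm, C. Schnell and J. Tsimerman [2] proved that $\mathcal N(L)$ is finite, extending the theorem of [9] on Hodge classes. Their theorem gives no rate of growth, and T. Grimm and J. Monnee [16] conjectured that the complexity of the vacuum locus is polynomial in $L$. For Hodge classes, equidistribution theorems and degree estimates may be found in [22, 23, 24]. We know of no earlier result that decides (1).

D. Castro, J.L. Montaña, L.M. Pardo and J. San Martín [8] met the same gap between a continuous model and discrete data in their study of condition numbers. They closed it with Davenport's lattice point estimate, using a uniform bound for the number of intervals in which a line meets the relevant set. We apply their idea to fluxes. Near the boundary of $S$ it applies only to some of the coordinates, and the remaining ones change the answer.

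## 1.1 The General Case

Let $r$ be the largest dimension of a rational $Q$–isotropic subspace. Implied constants may depend on the variation, and $L$ is always large.

**Theorem 1 (Main Theorem for the General Case)** *For every variation as above,*
$$\mathcal N(L)\ll L^{b/2}(\log L)^r .$$
*If the variation is balanced and $\rho\not\equiv0$, then $\mathcal N(L)\gg L^{b/2}$.*

For the Calabi–Yau families above, $\rho>0$. Indeed, $A_s(\Omega+\overline\Omega)$ is invertible for $0\ne\Omega\in H^{4,0}$, by local Torelli.

Our second statement identifies the correct main term. Let $\Lambda_s^\vee$ be the $Q$–dual lattice, and fix $0<c\le1/D$. Call $w\in\Lambda_s^\vee$ *short* if $h_s(w,w)<c$, and let $W_s$ be the span of the short vectors. Pairing with a basis of $W_s\cap\Lambda_s^\vee$ defines a map $\ell_s:H_s\to\mathbb R^k$, where $k=\dim W_s$. We shall see that $\ell_s$ maps $H_s^+$ onto $\mathbb R^k$.

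We keep only the integrality conditions $\ell_s(v)\in\mathbb Z^k$. Namely, we define a measure on $H_s^+$ and a density on $S$ by
$$d\nu_s(v):=\sum_{n\in\mathbb Z^k}\delta(\ell_s(v)-n)\,dv,\qquad
\rho_L(s):=\frac1{K_bL^{b/2}}\int_{Q(v)\le L}|\det A_s(v)|\,d\nu_s(v).$$
They do not depend on the basis. Where there is no non–zero short vector, $\rho_L=\rho$.

**Theorem 2** *For every balanced variation and every fixed $0<c\le 1/D$, both $\mathcal N(L)$ and $\mathcal N^*(L)$ are equal to*
$$V(L)\int_S\rho_L+O\!\left(L^{(b-1)/2}(\log L)^r\right).$$

## 1.2 The One–Parameter Case

Let $S$ be a curve and $b_-=2$. Let $T$ be the monodromy at a puncture $p$. Some power $T^m$ is unipotent, and we put $N:=\frac1m\log T^m$. We call $p$ *maximal* if $N^4\neq0$. For fourfolds these are the large complex structure points.

At a maximal puncture, $\operatorname{im}N^4$ is a line and $\operatorname{im}N^3$ is a plane. Choose a basis $w_1,w_2$ of $\Lambda^\vee\cap\operatorname{im}N^3$ with $w_1\in\operatorname{im}N^4$. Define the non–zero rational number $\kappa_p$, up to sign, by
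$$Nw_2=\kappa_pw_1 .$$

**Theorem 3 (Main Theorem for the One–Parameter Case)** *For every balanced variation over a curve,*
$$\lim_{L\to\infty}\frac{\mathcal N(L)}{V(L)}=\lim_{L\to\infty}\frac{\mathcal N^*(L)}{V(L)}=\int_S\rho+\frac1{12}\sum_{p\ \mathrm{maximal}}|\kappa_p| .$$

Hence, when $\rho\not\equiv0$, Formula (1) holds over a curve if and only if there is no maximal puncture.

## 1.3 An application

The invariant part of the primitive cohomology of the sextic Dwork pencil has Hodge numbers $(1,1,1,1,1)$ and a maximal puncture (cf. [17]). So (1) fails for the mirror sextic. It also fails in the original type IIB setting.

**Corollary 4** *Let $H'$ be a polarized integral variation with Hodge numbers $(1,1,1,1)$ over a curve $S'$, having a puncture with $N^3\ne0$, as the mirror quintic does. Let $H''$ be the $H^1$ of the universal elliptic curve over a modular curve $S''$. Then $H'\otimes H''$ over $S=S'\times S''$ satisfies*
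$$\liminf_{L\to\infty}\frac{\mathcal N^*(L)}{V(L)}>\int_S\rho .$$

## 1.4 Additional Comments

Period maps are transcendental, so we replace the Milnor–Thom bounds of [8] by o–minimality, which is available thanks to [3]. Davenport's estimate was extended to o–minimal structures in [4]. Summing over narrow coordinates while integrating over wide ones is the slicing method of [6].

The vanishing of the top components of a class of bounded norm near the boundary is already used in [9]. Vacua with this property have been studied by physicists, for instance in [19]. Here they play the role of the reducible orbits of arithmetic invariant theory [5, 21].

We do not know whether the logarithm in Theorem 1 is needed. We evaluate $\lim\int_S\rho_L$ only for curves. We prove the polynomial bound on components expected in [16], but not the sharp o–minimality conjectured there. All our results concern a fixed variation and large $L$.

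Section 2 collects the tools for Theorems 1 and 2, which are proved in Section 3. Section 4 does the same for Theorem 3, which is proved in Section 5. Section 6 contains the proof of Corollary 4.

# 2 Basic notions and notations

## 2.1 Hodge norms and tame charts

Put $|v|:=h_s(v,v)^{1/2}$. The functional $Q(\cdot,w)$ has norm $|w|$, and $Q(v,w)=h_s(v,w)$ for $v\in H_s^+$. In a flat trivialization, the Euclidean volume $d\mathrm{vol}$ of $h_s$ does not depend on $s$. It gives $\Lambda$ covolume $\sqrt D$.

Choose a smooth compactification of $S$ with normal crossing boundary. Cover $S$ by finitely many charts $(\Delta^*)^a\times\Delta^{a'}$, each obtained by shrinking a larger one. Write the punctured coordinates as $e^{2\pi iz_j}$. The *strip* $0\le\operatorname{Re}z_j<1$ maps bijectively onto the chart, and the local system is trivial on it.

Period maps are Lipschitz for the Poincaré metric [20, §3]. Hence, in the balanced case, $\rho$ is bounded by a multiple of the Poincaré volume in each chart, and
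$$\int_S\rho<\infty .\tag{2}$$

"Definable" means definable in the o–minimal structure $\mathbb R_{\mathrm{an},\exp}$. The members of a definable family have a bounded number of connected components, and derivatives of definable maps are definable [15].

A positive definite form $h$ is *$R$–reduced* in a basis $e_1,\dots,e_b$ if its Gram matrix satisfies
$$|h_{ij}|\le Rh_{ii}\ \ \text{for all } i,j,\qquad h_{ii}\le Rh_{jj}\ \ \text{for } i<j,\qquad \prod_ih_{ii}\le R\det(h_{ij}).$$
These conditions describe Siegel sets. The following statement is due to B. Bakker, B. Klingler and J. Tsimerman ([3, Theorem 1.5 and Section 4], cf. also [2]).

**Theorem 5** *On each strip, even after widening it by a bounded amount, the map $z\mapsto h_z$ is definable. Moreover, there are a constant $R$ and finitely many bases of $\Lambda\otimes\mathbb Q$ such that every $h_z$ is $R$–reduced in one of them.*

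## 2.2 Davenport's discrepancy bounds

We use the following form of the estimate of [11].

**Lemma 6** *Fix a subgroup $\Gamma\subseteq\mathbb Z^d$ of finite index and a definable family of functions $\mathbb R^d\to\{0,1,\dots,M\}$. Let $\mu$ be a member supported in $\prod_i[-B_i,B_i]$, where all $B_i\ge1$. Then, uniformly in $\mu$ and in $a\in\mathbb R^d$,*
$$\sum_{v\in a+\Gamma}\mu(v)=\frac1{\operatorname{covol}\Gamma}\int\mu+O\!\left(\frac{B_1\cdots B_d}{\min_iB_i}\right).$$

*Proof.–* Splitting into cosets, we may assume $\Gamma=q\mathbb Z^d$. On any line parallel to an axis, $\mu$ is a step function with $O(1)$ steps. Hence $q$ times its sum over a progression of step $q$ differs from its integral by $O(1)$. Replace the $d$ sums by integrals, one at a time. The $i$–th replacement costs $O(\prod_{j\ne i}B_j)$. ∎

## 2.3 Successive minima and short vectors

On $\Lambda_s^\vee$ the form $Q$ takes values in $D^{-1}\mathbb Z$. Any two short vectors satisfy $|Q(w,w')|<1/D$. So $W_s$ is isotropic, and $k\le r\le b/2$.

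The two components $w^\pm\in H_s^\pm$ of an isotropic vector have equal norms. Thus
$$\|Q(\cdot,w)|_{H_s^+}\|=|w|/\sqrt2\qquad(w\in W_s).\tag{3}$$
In particular $\ell_s(H_s^+)=\mathbb R^k$. Also $\ell_s(\Lambda_s)=\mathbb Z^k$, because $W_s\cap\Lambda_s^\vee$ is primitive.

Let $t_1(s)\le\dots\le t_b(s)$ be the successive minima of $\Lambda_s^\vee$ for the Hodge norm.

**Lemma 7** *There is a partition of $S$ into finitely many definable subsets $F$ of strips with the following properties. On each $F$, fixed independent vectors $w_1,\dots,w_b\in\Lambda^\vee$ satisfy $|w_i|=t_i$, and $W_s=\langle w_1,\dots,w_k\rangle$ with $k$ fixed. Moreover:*

i) *If $v=\sum_j c_jw_j$, then $|c_j|\ll|v|/t_j$.*

ii) *$|h_s(w_i,w_j)|\le t_j^2$ for all $i,j$.*

iii) *Let $(q^{ij})$ be the inverse of $(Q(w_i,w_j))$. If $q^{ij}\neq0$, then $t_it_j\ll1$.*

iv) *$t_it_{b+1-i}\asymp1$ for all $i$.*

*Proof.–* Let $w_1,\dots,w_b$ realize the minima at $s$. By Minkowski's second theorem, $\prod_i t_i\asymp1$ and the $w_i$ span a sublattice of bounded index. For $i<j$ we have $|w_j\pm w_i|\ge|w_j|$, whence $|h_s(w_i,w_j)|\le t_i^2/2$. This gives ii), and shows that $h_s$ is $O(1)$–reduced in this basis.

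Siegel's finiteness theorem [7, §4] says that only finitely many integer matrices of bounded non–zero determinant carry a point of a given Siegel set into that set. By Theorem 5, only finitely many bases $(w_i)$ therefore occur on each strip. Comparing their norms with each other and with $\sqrt c$ gives a definable partition on which the basis and $k$ are fixed. We remove the overlaps of the charts, which are also definable.

Item i) follows from $\prod_i t_i\asymp1$, Cramer's rule and Hadamard's inequality. It says that the $Q$–dual basis satisfies $|w_j^*|\ll1/t_j$. So $|q^{ij}|=|Q(w_i^*,w_j^*)|\ll1/(t_it_j)$. As $q^{ij}$ is constant on $F$, iii) follows.

Finally, there is a permutation $\pi$ with $q^{i\pi(i)}\ne0$ for all $i$. Then $t_it_{\pi(i)}\ll1$, and the product of these numbers is $\asymp1$. Hence each is $\asymp1$, and sorting gives iv). ∎

## 2.4 The volume of a slice

Assume that the variation is balanced. Work on an open set with a flat trivialization. Let $\ell:H\to\mathbb R^k$ be a fixed linear map that is surjective on every $H_s^+$. The *slice* $X_n:=\ell^{-1}(n)$ carries the measure $\delta(\ell(v)-n)\,d\mathrm{vol}$. Put
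$$E_n:=\{(s,v):v\in H_s^+\cap X_n\}.$$

**Lemma 8** *The set $E_n$ is a manifold of dimension $b-k$. The projection $E_n\to X_n$ pulls the measure of $X_n$ back to*
$$|\det A_s(v)|\,\delta(\ell(v)-n)\,dv .$$
*Its critical points are exactly the degenerate pairs.*

*Proof.–* Let $E:=\{(s,v):v\in H_s^+\}$. Near $s_0$, parametrize $E$ by $v=\frac12(1+C_s)v_0$ with $v_0\in H_{s_0}^+$. The differential of the projection $E\to H$ at $(s_0,v_0)$ is the direct sum of the identity of $H_{s_0}^+$ and of $-A_{s_0}(v_0)$. So $d\mathrm{vol}$ pulls back to $|\det A_s(v)|\,dv$.

The map $\ell$ is a submersion on both $E$ and $H$, and it commutes with the projection. Dividing both volume forms by $d\ell_1\wedge\dots\wedge d\ell_k$ gives the statement. ∎

# 3 The general case

## 3.1 A box containing the fluxes

Fix a set $F$ of Lemma 7, and use the coordinates $n_i:=Q(v,w_i)$ on $H$. They identify $\Lambda$ with a subgroup of finite index of $\mathbb Z^b$.

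For a list $\tau=(\tau_1,\dots,\tau_k)$ of integral powers of two, put
$$F_\tau:=\{s\in F:\ \tau_i/2<\max(t_i(s),L^{-1/2})\le\tau_i\ \text{ for } i\le k\}.$$
There are $O((\log L)^k)$ non–empty sets $F_\tau$, and they have $L^{-1/2}\le\tau_i\le1$. All of them belong to one definable family, with parameters $\tau$ and $L$. Define
$$B_i:=\sqrt L\,\tau_i,\quad B_{b+1-i}:=\sqrt L/\tau_i\quad(i\le k),\qquad B_i:=\sqrt L\quad(k<i\le b-k).$$
Then
$$B_1\cdots B_b=L^{b/2},\qquad B_i\ge1\ \text{ for all } i,\qquad B_i\ge\sqrt L\ \text{ for } i>k.\tag{4}$$

**Proposition 9** *Let $s\in F_\tau$, and let $v\in H_s^+$ be a real vector with $Q(v)\le L$ and $\ell_s(v)\in\mathbb Z^k$. Then $|n_i|\ll B_i$ for all $i$. In particular $|n_i|\ll L$.*

*Proof.–* First, $|n_i|\le\sqrt L\,t_i$. Therefore $n_i\ne0$ implies $t_i\ge L^{-1/2}$. For $i\le k$ this is because $n_i$ is an integer. For $i>k$ it is because $t_i\ge\sqrt c$.

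Write $v=\sum_j c_jw_j$, so that $c_j=\sum_iq^{ji}n_i$. If $c_j\ne0$, some $i$ has $q^{ji}n_i\ne0$. Lemma 7 iii) then gives $t_j\ll\sqrt L$. Now self–duality and Lemma 7 i), ii) yield
$$|n_i|=|h_s(v,w_i)|\le\sum_j|c_j|\,t_j^2\ll\sqrt L\,\max_{c_j\ne0}t_j\ll L .$$
Thus $|n_i|\ll\min(\sqrt L\,t_i,L)$. By Lemma 7 iv), this is $O(B_i)$ in each of the three ranges of $i$. ∎

## 3.2 Davenport's discrepancy in the general case

Assume that the variation is balanced. For $v\in H$ with $Q(v)\le L$, let $\mu(v)$ be the number of $s\in F_\tau$ such that $v\in H_s^+$ and $(s,v)$ is non–degenerate. Let $\mu'(v)$ be $1$ if some $s\in F_\tau$ gives a degenerate pair with $v\in H_s^+$, and $0$ otherwise. Both functions are set to zero when $Q(v)>L$.

The points counted by $\mu(v)$ are isolated in $\{s\in F_\tau:C_sv=v\}$. So $\mu$ is uniformly bounded, and $\mu,\mu'$ range over definable families.

**Proposition 10** *With these notations, uniformly in $\tau$,*
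$$\sum_{v\in\Lambda}\mu(v)=V(L)\int_{F_\tau}\rho_L+O(L^{(b-1)/2}),\qquad\sum_{v\in\Lambda}\mu'(v)\ll L^{(b-1)/2}.$$

*Proof.–* The map $\ell=\ell_s$ may be taken constant on $F$. The lattice $\Lambda$ is the disjoint union of the sets $\Lambda\cap X_n$, $n\in\mathbb Z^k$. Each is a coset of $\Lambda\cap\ker\ell$. This lattice has covolume $\sqrt D$ for the measure of the slice, since $\ell(\Lambda)=\mathbb Z^k$.

By Proposition 9, only $O(B_1\cdots B_k)$ of these slices meet the supports of $\mu$ and $\mu'$. On each of them the supports lie in a box with sides $O(B_{k+1}),\dots,O(B_b)$. Lemma 6 and (4) give
$$\sum_{v\in\Lambda\cap X_n}\mu(v)=\frac1{\sqrt D}\int_{X_n}\mu+O\!\left(L^{-1/2}B_{k+1}\cdots B_b\right),$$
and the same holds for $\mu'$. By (4), the errors add up to $O(L^{(b-1)/2})$.

By Lemma 8 and the area formula,
$$\int_{X_n}\mu=\int_{F_\tau}\int_{v\in H_s^+,\ Q(v)\le L}|\det A_s(v)|\,\delta(\ell(v)-n)\,dv .\tag{5}$$
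Summing over $n$ proves the first assertion.

By Lemma 8 and Sard's theorem, $\int_{X_n}\mu'=0$ for every $n$. This proves the second. ∎

**Lemma 11** *As $L\to\infty$, $\rho_L\to\rho$ pointwise. For fixed $\varepsilon>0$, we have $\rho_L(s)\ll_\varepsilon\rho(s)$ whenever $t_1(s)\ge\varepsilon L^{-1/2}$.*

*Proof.–* After the substitution $v=\sqrt L\,u$, the density $\rho_L(s)$ becomes a Riemann sum for $\rho(s)$ in the variables $\ell_s(u)$, with mesh $L^{-1/2}$. This gives the limit.

By (3), the functionals $Q(\cdot,w)$ on $H_s^+$, for $w\in W_s\cap\Lambda_s^\vee$, form a lattice of minimum at least $t_1/\sqrt2$. Its dual lattice indexes the slices. By transference, that dual has covering radius $O(1/t_1)=O_\varepsilon(\sqrt L)$. Hence the ball of radius $\sqrt L$ has $\nu_s$–measure $O_\varepsilon(L^{b_+/2})$.

The function $\det A_s(v)$ is a homogeneous polynomial of degree $b_-$ in $v$. All norms on such polynomials are equivalent, so it is $O(L^{b_-/2}\rho(s))$ on that ball. Multiplying the two bounds concludes the proof. ∎

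## 3.3 Proof of Theorems 1 and 2

*Proof of Theorem 2.–* Summing Proposition 10 over the $O((\log L)^r)$ sets $F_\tau$ gives the formula for $\mathcal N^*(L)$.

A component that is not a non–degenerate point contains a degenerate vacuum $(s,v)$, with $s$ in some $F_\tau$. It then contains the image of a whole component of $\{s\in F_\tau:C_sv=v\}$, and $\mu'(v)=1$. Each such set has $O(1)$ components. So the second assertion of Proposition 10 bounds $\mathcal N(L)-\mathcal N^*(L)$ as required. ∎

*Proof of Theorem 1.–* Proposition 9 does not require the variation to be balanced. Together with (4), it shows that $O(L^{b/2})$ lattice vectors give vacua with $Q(v)\le L$ over a given $F_\tau$. Each gives $O(1)$ components. Summing over the sets $F_\tau$ proves the upper bound.

In the balanced case, Lemma 11 and Fatou's lemma give $\liminf\int_S\rho_L\ge\int_S\rho$. The lower bound follows from Theorem 2. ∎

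# 4 Hodge structures near a puncture

## 4.1 The rescaled variation

In this Subsection the base is a curve and the weight is arbitrary. Let $z=x+iy$ be the strip coordinate at a puncture.

The Jacobson–Morozov theorem gives a rational grading $H=\bigoplus_jH_j$ with the following properties:

- $NH_j\subseteq H_{j-2}$;
- $N^j:H_j\to H_{-j}$ is bijective for $j\ge0$;
- $Q(H_i,H_j)=0$ unless $i+j=0$.

Let $g$ be the least gap between two weights $j$ that occur, with $g:=2$ if $N=0$. Let $\Theta_y$ act on $H_j$ by $y^{j/2}$. It preserves $Q$. For $\zeta=\xi+i\eta$ in the upper half plane, put
$$C^y_\zeta:=\Theta_y\,C_{y\zeta}\,\Theta_y^{-1}.$$

The next statement is a standard consequence of W. Schmid's theorems. We include the derivation in order to record the error term.

**Lemma 12** *As $y\to\infty$, we have $C^y_\zeta=C^\infty_\zeta+O(y^{-g/2})$, together with first derivatives, locally uniformly in $\zeta$. The operator $C^\infty:=C^\infty_i$ exchanges $H_j$ and $H_{-j}$, the form $Q(\cdot,C^\infty\cdot)$ is positive definite, and*
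$$C^\infty_{\xi+i\eta}=e^{\xi N}\Theta_\eta^{-1}\,C^\infty\,\Theta_\eta e^{-\xi N}.\tag{6}$$

*Proof.–* By the nilpotent orbit theorem [20], the Hodge filtration is $\mathcal F_z=e^{zN}\Psi(e^{2\pi iz/m})$, with $\Psi$ holomorphic at $0$. Let $\mathcal F^0$ be the graded filtration induced by $\Psi(0)$ on the spaces $H_{\le j}/H_{<j}\cong H_j$. Then $\Psi(0)=\gamma\mathcal F^0$, where $\gamma-1$ strictly lowers weights.

We have $\Theta_yN\Theta_y^{-1}=N/y$ and $\Theta_y\gamma\Theta_y^{-1}=1+O(y^{-g/2})$. Also, $e^{2\pi iy\zeta/m}$ is exponentially small. Therefore
$$\Theta_y\mathcal F_{y\zeta}=e^{\zeta N}\left(1+O(y^{-g/2})\right)\mathcal F^0,$$
with an error holomorphic in $\zeta$.

By [20, Theorem 6.16], $\mathcal F^0$ defines a split polarized mixed Hodge structure. For such a structure, $e^{\zeta N}\mathcal F^0$ is a polarized Hodge structure for every $\zeta$ in the upper half plane, and its Weil operator at $i$ exchanges $H_j$ and $H_{-j}$ ([20, §6], [10, §3]). The Weil operator depends real–analytically on the filtration, so the estimates follow.

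Identity (6) follows from $e^{\zeta N}\mathcal F^0=e^{\xi N}\Theta_\eta^{-1}e^{iN}\mathcal F^0$. ∎

For $z$ in the strip, $z/y=i+O(1/y)$. Hence, for a fixed norm $\|\cdot\|$,
$$h_z(v,v)\asymp\sum_jy^j\|v_j\|^2 .\tag{7}$$

## 4.2 The possible weights

**Lemma 13** *Assume that the weight is even, $b_-=2$ and $N\ne0$. Then exactly one of the following holds.*

i) *There is only one positive weight. It is $1$ or $2$, and it equals $g$.*

ii) *The puncture is maximal, $g=2$, and the positive weights are $2$ and $4$, each of multiplicity one. The form $Q$ is positive definite on $H_0$, and $C^\infty$ is the identity there.*

*Proof.–* The space $H_{>0}$ is isotropic, so its dimension is at most $2$. We have $\dim H_j\ge\dim H_{j+2}$ for $j\ge0$. For odd $j>0$, the form $Q(\cdot,N^j\cdot)$ is symplectic on $H_j$, so $\dim H_j$ is even.

The only possible lists of positive weights are therefore $(1,1)$, $(2)$, $(2,2)$ and $(2,4)$. In the last case the non–zero weights span a space of signature $(2,2)$. Hence $H_0$ is positive definite, and the positivity of $Q(\cdot,C^\infty\cdot)$ forces $C^\infty=1$ on it. ∎

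# 5 The one–parameter case

Let $S$ be a curve with $b_-=2$. Consider a puncture with $N\ne0$, and let $j$ be its largest weight.

By (7), the vectors of $\Lambda^\vee$ outside $H_{<0}$ have Hodge norm bounded below on the strip. We choose $c$ so small that none of them is short, at any such puncture. Then $W_z=H_{<0}$ for large $y$.

Fix a large constant $M$. We call the part of the strip where $y^j>ML$ the *deep region*. Outside the deep regions, (7) gives $t_1\gg L^{-1/2}$ on all of $S$.

Let $z$ be in a deep region, and let $v$ lie in the support of $\nu_z$ with $Q(v)\le L$. For $w$ in a fixed basis of $\Lambda^\vee\cap H_{-j}$, the integer $Q(v,w)$ is $O(\sqrt L\,y^{-j/2})$. It vanishes if $M$ is large. So only slices with $v_j=0$ contribute there.

## 5.1 On fluxes orthogonal to all short vectors

**Proposition 14** *The slice $n=0$ contributes $O(L^{-1/2})$ to the integral of $\rho_L$ over a deep region.*

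*Proof.–* This slice is $H_{\le0}$. Let $v\in H_{\le0}$ be self–dual at a point $z$ of the region, with $Q(v)\le L$. By (7), $\|v_0\|\ll\sqrt L$. As $g\le2$, Lemma 12 gives
$$\Theta_yv=C^\infty\Theta_yv+O(y^{-g/2}\sqrt L).$$
The first term on the right has no component in $H_{-g}$. Hence $\|v_{-g}\|\ll\sqrt L$.

In case i) of Lemma 13, this bounds all coordinates of the slice, whose dimension is at most $b-1$. In case ii), the slice has dimension $b-2$, and its one remaining coordinate is $O(L)$ by Proposition 9.

In both cases these vectors fill a volume $O(L^{(b-1)/2})$. Each is non–degenerate at $O(1)$ points of the strip. We conclude by the area formula, as in (5). ∎

## 5.2 The contribution of a maximal puncture

**Proposition 15** *At a maximal puncture $p$, the integral of $\rho_L$ over the deep region tends to $|\kappa_p|/12$.*

*Proof.–* Let $w_1,w_2$ be as in Subsection 1.2, and write $\kappa=\kappa_p$. Put $e:=w_1$, and let $f$ be the component of $w_2$ in $H_{-2}$. Then $Nf=\kappa e$. Choose $e^*\in H_4$ and $f^*\in H_2$ with $Q(e^*,e)=Q(f^*,f)=1$. Write
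$$u=p_1e^*+p_2f^*+u_0+\beta f+\alpha e,\qquad u_0\in H_0 .$$
In these coordinates,
$$Q(u)=2p_1\alpha+2p_2\beta+Q(u_0),\qquad d\mathrm{vol}=dp_1\,dp_2\,du_0\,d\beta\,d\alpha .$$
Also $C^\infty f^*=\lambda f$ for some $\lambda>0$.

By Proposition 14, we need only consider the slices $Q(v,w_1)=0$, $Q(v,w_2)=n$, with $n\in\mathbb Z\setminus\{0\}$.

*Rescaling.* Substitute $v=\sqrt L\,\Theta_y^{-1}u$. Then $u$ is self–dual for $C^y_{z/y}$. Let $A^y$ be the corresponding derivative in the variable $\zeta$. With respect to $dx\,dy$ and $d\xi\,d\eta$ we have
$$|\det A_z(v)|\,dv=L^{b/2}y^{-2}|\det A^y_{z/y}(u)|\,du,$$
$$\delta(Q(v,w_1))\,\delta(Q(v,w_2)-n)=\frac{y^3}{L}\,\delta(p_1)\,\delta\!\left(p_2-\frac{ny}{\sqrt L}\right).$$
So these slices contribute to $K_b\,\rho_L(z)$ the quantity
$$\frac yL\sum_{n\ne0}G_z\!\left(\frac{ny}{\sqrt L}\right),\qquad G_z(a):=\int_{Q(u)\le1}|\det A^y_{z/y}(u)|\,\delta(p_1)\,\delta(p_2-a)\,du,\tag{8}$$
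where $u$ runs over the self–dual space of $C^y_{z/y}$.

By Lemma 12, the functions $G_z$ are uniformly bounded and have uniformly bounded support. As $y\to\infty$, they converge to the function $G$ defined in the same way by $C^\infty_\zeta$ at $\zeta=i$.

*The limit function.* We compute $G$ with Lemma 8. By (6), the self–dual vectors at $\xi+i\eta$ in the slice $p_1=0$, $p_2=a$ are
$$e^{\xi N}\left(af^*+u_0+\lambda\eta^2af\right),\qquad u_0\in H_0 .$$
The coordinate $\alpha$ vanishes identically for $\xi=0$. At $\zeta=i$ we have $\partial_\xi\alpha=\kappa\lambda a$ and $\partial_\eta\beta=2\lambda a$. The Jacobian matrix in the variables $(\xi,\eta,u_0)$ is thus block triangular, with determinant $\pm2\kappa\lambda^2a^2$. Hence
$$G(a)=2|\kappa|\lambda^2a^2\,K_{b-4}\,(1-2\lambda a^2)_+^{(b-4)/2}.$$
The substitution $t=2\lambda a^2$ gives
$$\int_0^\infty aG(a)\,da=\frac{|\kappa|K_{b-4}}4\int_0^1t(1-t)^{b/2-2}dt=\frac{|\kappa|K_{b-4}}{4\cdot\frac b2\left(\frac b2-1\right)}=\frac{|\kappa|K_b}{4\pi^2}.$$

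*Integration.* Integrate (8) over the deep region and put $y=\sigma\sqrt L$. The lower limit for $\sigma$ is $(ML)^{1/4}L^{-1/2}$, which tends to $0$. The new integrand $\sigma\sum_{n\ne0}G_z(n\sigma)$ is uniformly bounded, and it vanishes for $\sigma$ beyond a fixed bound. By dominated convergence, the limit is
$$\int_0^\infty\sigma\sum_{n\ne0}G(n\sigma)\,d\sigma=\sum_{n\neq0}\frac1{n^2}\int_0^\infty aG(a)\,da=\frac{\pi^2}3\cdot\frac{|\kappa|K_b}{4\pi^2}=\frac{|\kappa|K_b}{12}.$$
Dividing by $K_b$ gives the statement. ∎

## 5.3 Proof of Theorem 3

*Proof of Theorem 3.–* By Theorem 2, it suffices to compute the limit of $\int_S\rho_L$.

Outside the deep regions, Lemma 11 and (2) allow dominated convergence, and the integral tends to $\int_S\rho$.

In case i) of Lemma 13, the only slice contributing in the deep region is $n=0$. It is negligible by Proposition 14. In case ii), the deep region contributes $|\kappa_p|/12$ by Proposition 15. ∎

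# 6 Applications: On type IIB vacua of one–parameter threefolds

Here $b=8$ and $b_-=4=\dim_{\mathbb R}S$. Let $z_1=x_1+iy_1$ be the coordinate at the given puncture of $S'$, and $z_2=x_2+iy_2$ the coordinate at a cusp of $S''$. Let $N_1,N_2$ be the logarithms of the monodromies.

The tensor product of the two gradings splits $H$ into eight rational lines $H_{j,k}$, with $j\in\{\pm1,\pm3\}$ and $k=\pm1$. Let $\Theta_y$ act on $H_{j,k}$ by $y_1^{j/2}y_2^{k/2}$. Lemma 12, applied to each factor, shows that the rescaled Weil operators converge with their first derivatives as $y_1,y_2\to\infty$. The limit satisfies (6) in each variable, and $C^\infty$ exchanges $H_{j,k}$ and $H_{-j,-k}$.

Put
$$W:=H_{1,-1}\oplus H_{-3,1}\oplus H_{-1,-1}\oplus H_{-3,-1}.$$
This is the sum of the lines with $j+2k<0$. It is a maximal isotropic subspace.

**Lemma 16** *Let $a_1\in H_{-1,1}$ and $a_2\in H_{3,-1}$ be non–zero. For the limit variation at $\zeta=(i,i)$, the unique self–dual vector of the slice $a_1+a_2+W$ is non–degenerate.*

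*Proof.–* By (6), the self–dual vector of this slice at $\zeta=\xi+i\eta$ is
$$u(\zeta)=e^{\xi_1N_1+\xi_2N_2}\left(a_1+a_2+\eta_1^{-1}\eta_2\,C^\infty a_1+\eta_1^3\eta_2^{-1}\,C^\infty a_2\right).$$
By Lemma 8, we must show that $\zeta\mapsto u(\zeta)$ has rank $4$ at $(i,i)$.

The two $\eta$–derivatives span $H_{1,-1}\oplus H_{-3,1}$, because the exponent vectors $(-1,1)$ and $(3,-1)$ are independent. Modulo this plane, $\partial_{\xi_1}u=N_1C^\infty a_1$ spans $H_{-1,-1}$. Finally, $\partial_{\xi_2}u$ has the non–zero component $N_2C^\infty a_2$ in $H_{-3,-1}$. ∎

*Proof of Corollary 4.–* Fix non–zero lattice vectors $v_1\in H_{-1,1}$ and $v_2\in H_{3,-1}$. For $\sigma\in\mathbb R_{>0}^2$, put
$$a_1:=(\sigma_2/\sigma_1)^{1/2}v_1,\qquad a_2:=(\sigma_1^3/\sigma_2)^{1/2}v_2 .$$
The two scalar factors can be prescribed arbitrarily. So there is a compact set $U\subset\mathbb R_{>0}^2$ of positive area on which the vector $u(i,i)$ of Lemma 16 satisfies $Q(u)\le1/2$. Consider the region
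$$\mathcal R_L:=\{0\le x_1,x_2<1,\ \ y_1=\sigma_1L,\ \ y_2=\sigma_2L^2,\ \ \sigma\in U\}.$$
Its Euclidean volume is $\asymp L^3$.

On $\mathcal R_L$, a fixed non–zero vector of $H_{j,k}$ has squared Hodge norm $\asymp L^{j+2k}$. Hence $W_z\supseteq W$ for large $L$, and equality holds because $W_z$ is isotropic.

In $\rho_L(z)$ we keep only the slice $v_1+v_2+W$. The substitution $v=\sqrt L\,\Theta_y^{-1}u$ carries it to $a_1+a_2+W$. As in (8), it produces two factors:

- $(y_1y_2)^{-2}$, from the change of coordinates on the base;
- $y_1^3y_2L^{-2}$, from the delta function, this being the determinant of $L^{-1/2}\Theta_y$ on $H/W$.

By Lemmas 12 and 16, the remaining rescaled integral is bounded below by a positive constant, uniformly for $\sigma\in U$. Therefore
$$\rho_L\gg\frac{y_1}{y_2L^2}\asymp L^{-3}\quad\text{on }\mathcal R_L .$$
It follows that $\int_{\mathcal R_L}\rho_L\ge c_0$ for some $c_0>0$ and all large $L$.

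Every compact set $S_0\subset S$ is disjoint from $\mathcal R_L$ for large $L$. By Lemma 11,
$$\liminf_{L\to\infty}\int_S\rho_L\ \ge\ \int_{S_0}\rho+c_0 .$$
Let $S_0$ exhaust $S$. The Corollary follows from (2) and Theorem 2. ∎

# References

[1] S. Ashok, M.R. Douglas. Counting flux vacua. *JHEP* 01 (2004) 060.

[2] B. Bakker, T.W. Grimm, C. Schnell, J. Tsimerman. Finiteness for self-dual classes in integral variations of Hodge structure. *Épijournal Géom. Algébrique* (2023).

[3] B. Bakker, B. Klingler, J. Tsimerman. Tame topology of arithmetic quotients and algebraicity of Hodge loci. *J. Amer. Math. Soc.* 33 (2020). Erratum, 36 (2023).

[4] F. Barroero, M. Widmer. Counting lattice points and o-minimal structures. *Int. Math. Res. Not.* (2014), 4932–4957.

[5] M. Bhargava, A. Shankar. Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves. *Ann. of Math.* 181 (2015).

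[6] M. Bhargava, A. Shankar, J. Tsimerman. On the Davenport–Heilbronn theorems and second order terms. *Invent. Math.* 193 (2013).

[7] A. Borel. *Introduction aux groupes arithmétiques.* Hermann, 1969.

[8] D. Castro, J.L. Montaña, L.M. Pardo, J. San Martín. On the uniform distribution of rational inputs with respect to condition numbers of Numerical Analysis. arXiv preprint, 2001.

[9] E. Cattani, P. Deligne, A. Kaplan. On the locus of Hodge classes. *J. Amer. Math. Soc.* 8 (1995).

[10] E. Cattani, A. Kaplan, W. Schmid. Degeneration of Hodge structures. *Ann. of Math.* 123 (1986).

[11] H. Davenport. On a principle of Lipschitz. *J. London Math. Soc.* 26 (1951), 179–183.

[12] F. Denef. Les Houches lectures on constructing string vacua. arXiv:0803.1194.

[13] F. Denef, M.R. Douglas. Distributions of flux vacua. *JHEP* 05 (2004) 072.

[14] M.R. Douglas, B. Shiffman, S. Zelditch. Critical points and supersymmetric vacua, III: string/M models. *Comm. Math. Phys.* 265 (2006).

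[15] L. van den Dries, C. Miller. Geometric categories and o-minimal structures. *Duke Math. J.* 84 (1996).

[16] T.W. Grimm, J. Monnee. Finiteness theorems and counting conjectures for the flux landscape. arXiv:2311.09295.

[17] M. Harris, N. Shepherd-Barron, R. Taylor. A family of Calabi–Yau varieties and potential automorphy. *Ann. of Math.* 171 (2010).

[18] Z. Lu, M.R. Douglas. Gauss–Bonnet–Chern theorem on moduli space. *Math. Ann.* 357 (2013).

[19] F. Marchesano, D. Prieto, M. Wiesner. F-theory flux vacua at large complex structure. *JHEP* 08 (2021) 077.

[20] W. Schmid. Variation of Hodge structure: the singularities of the period mapping. *Invent. Math.* 22 (1973).

[21] A. Shankar, A. Siad, A. Swaminathan, X. Wang. Geometry-of-numbers methods in the cusp. arXiv preprint, 2021.

[22] S. Tayou. On the equidistribution of some Hodge loci. *J. Reine Angew. Math.* 762 (2020).

[23] S. Tayou, N. Tholozan. Equidistribution of Hodge loci II. *Compos. Math.* 159 (2023).

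[24] D. Urbanik. Degrees of Hodge loci. arXiv preprint, 2024.
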